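\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathrm d}
\newcommand{\I}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\pk}{\mathrm{packed}}
\newcommand{\app}{\rightsquigarrow}

\title{Obliquely reflected Brownian motions\\ in the KPZ universality class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

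\begin{abstract}
We study Brownian motions on the line which keep their order through point-like collisions. The local time of a collision is shared by the two partners in proportions $p$ and $1-p$. For one-sided reflection, $p=1$, the long time limit is known to be the KPZ fixed point. We prove the same for every $p\neq\frac12$, for upper semicontinuous initial profiles up to the parabolic growth at which the limit blows up. Systems driven by the same noise converge jointly and are coupled through the directed landscape. The asymmetry may also vanish with time. For continuous profiles the convergence holds whenever $(2p-1)^4t\to\infty$, and the same threshold is shown to be necessary for our general theorem.
\end{abstract}

\section{Introduction}

In 1965 Harris~\cite{Har} considered independent Brownian particles on the line, labelled according to their order. A tagged particle then has Gaussian fluctuations of size $t^{1/4}$. The picture changes once the collision rule is made asymmetric,
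\begin{equation}\label{model}
\D x_j(t)=\D B_j(t)+p\,\D\Lambda_{j-1}(t)-q\,\D\Lambda_j(t),\qquad p+q=1 .
\end{equation}
Here the $B_j$ are independent standard Brownian motions and $\Lambda_j$ is the collision local time which enforces $x_j\le x_{j+1}$. By reflection it suffices to consider $\frac12<p\le1$, and we set
\[
\gamma=p-q,\qquad \tau=q/p .
\]
For all these values the system is expected to be in the Kardar-Parisi-Zhang (KPZ) universality class.

The one-sided case $p=1$ is well understood. Weiss, Ferrari and Spohn~\cite{WFS} proved convergence to Airy processes for packed, periodic and Poisson initial conditions and for their three mixtures. Nica, Quastel and Remenik~\cite{NQR} extended this to profiles of at most linear growth, the limit being the KPZ fixed point of~\cite{MQR}. The underlying last passage percolation converges to the directed landscape~\cite{DOV}.

These works rest on determinantal transition probabilities and on a variational formula, and both are lost for $p<1$. Sasamoto and Spohn~\cite{SS} derived a one-point formula for half-Poisson data, analyzed it formally, and conjectured GOE Tracy-Widom fluctuations for periodic data. Recently Banerjee, Budhiraja and Rudzis~\cite{BBR} proved that the stationary system converges to the KPZ equation when $\gamma^4t$ is of order one. For the asymmetric simple exclusion process (ASEP), Aggarwal, Corwin and Hegde~\cite{ACH1,ACH2} obtained the full scaling limit at fixed asymmetry and fixed density. Their theorems do not cover \eqref{model}, which arises from the ASEP in the limit of zero density.

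Our main result, Theorem~\ref{main}, extends the limit theorems of~\cite{WFS,NQR} to all $p\neq\frac12$. In particular it proves the conjecture of~\cite{SS} in the case of point interactions. The parameter $p$ may depend on time, subject only to $\gamma^4t\to\infty$. The corresponding conjecture for general smooth interaction potentials is not addressed.

The proof uses a queue which commutes with the dynamics. The one-point distributions of a profile, after it has passed through any number of such queues, determine its law. This idea is due to Vir\'ag~\cite{Vir}, who applied it to polymer models and suggested that it should be usable for the ASEP. Polymer partition functions depend linearly on the initial data, and \eqref{model} has no such property. We replace linearity by a duality, which also gives a union bound over initial conditions. Tightness comes from a comparison of gaps.

The material is organized as follows. Section~\ref{secModel} constructs the dynamics and establishes the commutation and the duality. The main theorem is stated in Section~\ref{secMain}. Section~\ref{secQ} explains how queues identify a limit. Packed initial conditions, the only case for which an exact formula is needed, are treated in Section~\ref{secPacked}. General initial conditions follow in Section~\ref{secGen}.

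\section{Obliquely reflected Brownian motions and related models}\label{secModel}

We define the infinite system as a monotone limit of finite ones. Its algebraic properties are inherited from the ASEP.

\subsection{Skorokhod construction and attractiveness}

A \emph{configuration} is a nondecreasing sequence $\zeta=(\zeta_j)_{j\in\Z}$ in $[-\infty,\infty]$. Infinite entries stand for absent particles, and a gap next to an absent particle counts as infinite. We call $\zeta$ \emph{half-infinite} if $\zeta_j=-\infty$ for all sufficiently negative $j$; this includes the finite configurations. The counting function is
\[
N_\zeta(v)=\sup\{j:\zeta_j<v\}.
\]
The packed configuration has $\zeta^\pk_j=0$ for $j\ge1$ and no other particles.

For a finite configuration with labels $a,\dots,b$ we read \eqref{model} with $\Lambda_{a-1}=\Lambda_b=0$. The other $\Lambda_j$ start at $0$, are nondecreasing, and increase only when $x_j=x_{j+1}$. For the gaps this is a Skorokhod problem of Harrison-Reiman type. It has a unique solution, which is a Lipschitz function of the initial data and of the (c\`adl\`ag) driving paths in the uniform norm, see~\cite{HR,KPS} and~\cite[Chapter 14]{Whi}.

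We recall the approximation by the ASEP~\cite{KPS}. Let particles $\eta_a<\dots<\eta_b$ on $\Z$ carry Poisson clocks of rate $p$ for left jumps and rate $q$ for right jumps. Let $I_j(t)$ be the time spent with $\eta_{j+1}=\eta_j+1$. Then $\eta_j(t)+\gamma t-pI_{j-1}(t)+qI_j(t)$ is a martingale. Therefore
\begin{equation}\label{asep}
L^{-1}\big(\eta_j(L^2t)-j+\gamma L^2t\big)
\end{equation}
solves \eqref{model} with the rescaled martingales in place of the $B_j$. The Lipschitz property gives $\E I_j(L^2t)=O(L)$, so suppressed jumps contribute negligibly to these martingales. As $L\to\infty$ they converge to independent Brownian motions determined by the clocks alone. Hence \eqref{asep} converges to the solution of \eqref{model}, jointly for several initial conditions.

\begin{lem}[Attractiveness, cf.~\cite{Sar}]\label{attr}
Let $x,x'$ be finite systems driven by the same noise. If $x_j\le x_j'$ for all $j$ at time $0$, then this holds at all times. The same is true for the inequalities $x_{j+1}-x_j\le x'_{j+1}-x'_j$.
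\end{lem}

\begin{proof}
Consider two exclusion processes with common clocks. A jump in one of them which could destroy one of the inequalities is also performed in the other. The claim passes to the limit.
\end{proof}

Let $Y_{k,n}(t)=\sup\sum_{i=k}^n(B_i(s_i)-B_i(s_{i-1}))$, the supremum being over $0=s_{k-1}\le s_k\le\dots\le s_n=t$. For $p=1$ the solution is $x_n(t)=\max_{k\le n}\{\zeta_k+Y_{k,n}(t)\}$, see~\cite{WFS}.

\begin{lem}\label{lemLPP}
A finite system with initial condition $\zeta$ and lowest label $a$ satisfies
\begin{equation}\label{lpp}
0\le\max_{a\le k\le n}\{\zeta_k+Y_{k,n}(t)\}-x_n(t)\le\sum_{j=a}^n\sum_{i>j}\tau^{i-j}\big(Y_{a,i}(t)-B_i(t)\big)<\infty .
\end{equation}
\end{lem}

\begin{proof}
The process $x$ is the one-sided system driven by $B_j-q\Lambda_j$. So the difference lies between $0$ and $\sum_{j=a}^nq\Lambda_j(t)$. In particular $x_i-\zeta_i\le Y_{a,i}$. Telescoping \eqref{model} gives $q\Lambda_j=\sum_{j<i\le b}\tau^{i-j}(x_i-\zeta_i-B_i)$. Finally $Y_{a,i}\ge B_i$, and $\E Y_{a,i}(t)$ grows at most linearly in $i$.
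\end{proof}

\begin{defin}
For half-infinite $\zeta$, $x(t)$ is the decreasing limit of the systems with labels $j\le b$, as $b\to\infty$. For general $\zeta$, $x(t)$ is the increasing limit of the systems with labels $j\ge a$, as $a\to-\infty$.
\end{defin}

The first limit is finite by \eqref{lpp}. In the second we allow the value $+\infty$; by \eqref{lpp} it does not occur for the admissible initial conditions of~\cite{WFS}. The well-posedness of the infinite system of equations is studied in~\cite{BBR} and will not be needed. Lemma~\ref{attr} extends to the limits.

If finite configurations with a common lowest label decrease to $\zeta$, then their evolutions decrease to that of $\zeta$. Indeed, they lie above it, and below the evolutions of their restrictions to any fixed set of labels $j\le b$. In particular, a half-infinite system may be restarted at an intermediate time.

\subsection{Queues and duality}

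Let $\tau>0$, $\mu>0$, and let $\zeta$ be half-infinite. We read the positions $\zeta_j$ as arrival times of customers. Services are offered at the points of an independent Poisson process of intensity $\mu$, each with an independent mark uniform on $[0,1]$. A service which finds $\ell$ customers waiting is \emph{used} if its mark exceeds $\tau^\ell$, and then the first customer leaves. We write $\sQ_\mu\zeta$ for the configuration of departure times. This is the continuous version of the queue in Martin's construction of the multi-type ASEP~\cite{Mar}.

Going through the services one by one, one sees that $\sQ_\mu\zeta$ is increasing in $\zeta$, is continuous under decreasing limits, and decreases when services are added. Moreover $\sQ_\mu\zeta^\pk$ is the half-Poisson configuration of density $\mu$.

A \emph{dual} system $y(t)$ is the mirror image of a half-infinite system. It has a highest label $m$ and evolves by \eqref{model} with $p$ and $q$ interchanged. Define
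\[
D(x,y)=\prod_{j\le m}\big(1-\tau^{N_x(y_j)-j+1}\big)_+,\qquad Z(x,y)=\sum_{j\le m}\tau^{N_x(y_j)-j+1}.
\]
Duality functions of this product type are known for the ASEP~\cite{CFG}. A different one is used in~\cite{SS}.

\begin{prop}\label{alg}
Let $\zeta$ be half-infinite and $x(t)$ its evolution.
\begin{itemize}
\item[(a)] The evolution of $\sQ_\mu\zeta$ at time $t$ has the law of $\sQ_\mu x(t)$.
\item[(b)] For every dual system, $\E D(x(t),y(0))=\E D(\zeta,y(t))$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1.} We prove the lattice version by a local relation of Yang-Baxter type. Define matrices indexed by $\ell\ge0$ with nonzero entries $\mathsf u(\ell,\ell+1)=1$, $\mathsf d(\ell,\ell-1)=1-\tau^\ell$, $\mathsf k(\ell,\ell)=\tau^\ell$. They satisfy
\[
\mathsf{uk}=\tau\mathsf{ku},\quad \mathsf{kd}=\tau\mathsf{dk},\quad \mathsf{ud}=1-\tau\mathsf k,\quad \mathsf{du}=1-\mathsf k .
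\]
For $c\ge0$ let
\[
W=\begin{pmatrix}1+c\mathsf k&\mathsf d\\ \mathsf u&1\end{pmatrix},\qquad
\widehat W=\begin{pmatrix}1&0\\ \mathsf u&0\end{pmatrix},
\]
with rows and columns indexed by $0,1$. Let $g$ be the ASEP generator on one bond, with rate $p$ for $01\to10$ and rate $q$ for $10\to01$. In the basis $00,01,10,11$ the relations above give
\begin{equation}\label{YB}
[g,W\otimes W]=\gamma\begin{pmatrix}0&\mathsf d&-\mathsf d&0\\-c\mathsf{ku}&1&-\mathsf{du}&0\\ c\mathsf{uk}&\mathsf{ud}&-1&0\\0&\mathsf u&-\mathsf u&0\end{pmatrix}=\gamma\big(\widehat W\otimes W-W\otimes\widehat W\big).
\end{equation}
For occupation variables $\eta,\xi$ with finitely many particles, let $A(\eta,\xi)$ be the $(\ell,\ell')$ entry of the ordered product $\prod_iW_{\eta(i),\xi(i)}$ over a large interval. Sum \eqref{YB} over the bonds. Only the terms with $\widehat W_{00}=1$ at one of the two empty end sites remain. They cancel if $\ell=\ell'=0$, and also if $c=0$. In both cases $A$ commutes with the ASEP generator.

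Take $\ell=\ell'=0$ and multiply by $c$ for each particle and by $(1+c)^{-1}$ for each site. The result is the transition kernel of a queue in discrete time. Each site offers a service with probability $c/(1+c)$, and the service is used as described above, or surely if there is an arrival at that site. For $c=0$ and $\ell'$ fixed by particle conservation, $A$ is a product of one factor $1-\tau^{\text{queue length}}$ for each particle of $\xi$. If $\eta$ and $\xi$ share no site, this is $D$ up to a constant factor, with $\ell$ the offset between the lowest labels. Both kernels are bounded, and so is the generator for a given number of particles. Hence they commute with the ASEP semigroup, whose transpose is the ASEP with $p,q$ interchanged.

\emph{Step 2.} Let $L\to\infty$ in \eqref{asep}, with $c=\mu/L$ for (a). The discrete queue converges to $\sQ_\mu$ along any convergent sequence of inputs, since almost surely no service coincides with an arrival. This gives (a) for finite systems. By the Cameron-Martin theorem, the law of a particle position at time $t>0$ is equivalent to its translates and so has no atoms. Thus ties do not occur in the limit. This gives (b) for finite systems in which the lowest dual label does not exceed the lowest label of $\zeta$. For a dual system with finitely many particles this condition can be met by adding particles which are then sent to $-\infty$.

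Finally we remove the truncations. Then $x$ decreases and $y$ increases, so each $N_x(y_j)$ converges. The factors of $D$ tend to $1$ geometrically as $j\to-\infty$, uniformly in the truncation. This gives (b), and (a) follows from continuity under decreasing limits.
\end{proof}

\section{The scaling limit}\label{secMain}

The directed landscape $\cL(u,S;r,T)$, $S<T$, is the continuous random field constructed in~\cite{DOV}. We set $\theta=\e^{-3}$ and use the following results of that paper. As $\e\to0$,
\begin{equation}\label{DOV}
\e\Big(Y_{\lfloor2u\e^{-2}\rfloor,\lfloor\theta+2r\e^{-2}\rfloor}(\theta)-2\theta-2(r-u)\e^{-2}\Big)\longrightarrow\cL(u,0;r,1)
\end{equation}
in law, locally uniformly. The field is invariant under translations and under $1{:}2{:}3$ scaling. Almost surely $|\cL(u,0;r,1)+(r-u)^2|\le C\log^2(2+|u|+|r|)$ for a random $C$. The process $\cA(r)=\cL(0,0;r,1)$ is the Airy$_2$ process minus $r^2$.

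Let $\e\to0$ along a sequence, with $p$ and the initial condition depending on $\e$. At time $t=T\theta/\gamma$ define the rescaled positions and the rescaled height function by
\begin{align*}
X_\e(r,T)&=\e\big(x_{\lfloor T\theta+2r\e^{-2}\rfloor}(t)-2T\theta-2r\e^{-2}\big),\\
h_\e(r,T)&=\e\big(T\theta+2r\e^{-2}-N_{x(t)}(2T\theta+2r\e^{-2})\big).
\end{align*}
For $p=1$ and $T=1$, $X_\e$ is the process studied in~\cite{WFS}. The two descriptions differ by a vanishing shear,
\begin{equation}\label{shear}
X_\e(r,T)<a\iff h_\e(r+\e a/2,T)<a+\e .
\end{equation}
Two parameters measure the effect of the partial asymmetry,
\[
\beta=\e^{-1}\log(1/\tau),\qquad\kappa=\beta^{-1}\log(1/\e).
\]
For fixed $p$ one has $\beta\to\infty$ and $\kappa\to0$. In general $\beta\to\infty$ means $\gamma^4t\to\infty$, and $\kappa\to0$ means $\gamma^4t/(\log t)^3\to\infty$.

\begin{defin}\label{defApp}
Let $f$ be upper semicontinuous on an open interval, with values in $[-\infty,\infty)$. We write $h_\e\app f$ if
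\begin{itemize}
\item[(i)] $\limsup h_\e(r_\e)\le f(r)$ whenever $r_\e\to r$;
\item[(ii)] for $c<f(r)$, each neighbourhood of $r$ contains an interval $J$ of positive length such that $\inf_Jh_\e\ge c$ for all small $\e$. If $\kappa\to0$, we only require $\sup_Jh_\e\ge c$.
\end{itemize}
\end{defin}

For $\kappa\to0$ this is the usual convergence of hypographs. In all cases it is implied by locally uniform convergence to a continuous function.

\begin{thm}\label{main}
Assume $\gamma^4t\to\infty$, for instance let $p\in(\frac12,1]$ be fixed. Let $T>0$, and let the initial conditions satisfy $h_\e(\cdot,0)\app f\not\equiv-\infty$ on $\R$ and
\begin{equation}\label{growth}
h_\e(r,0)\le C+cr^2\quad\text{for all }r\text{ and }\e,\qquad\text{with }0<c<1/T .
\end{equation}
Then, in law and locally uniformly in $r$, both $X_\e(r,T)$ and $h_\e(r,T)$ converge to
\begin{equation}\label{limit}
\sup_{u\in\R}\{f(u)+\cL(u,0;r,T)\}.
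\end{equation}
For finitely many times and initial conditions, driven by the same Brownian motions, the convergence holds jointly with a single $\cL$.
\end{thm}

\begin{rem}\label{random}
The initial data may be random and independent of the noise, provided that $h_\e(\cdot,0)\app f$ almost surely in some coupling and \eqref{growth} holds with tight constants $C=C_\e$. To see this, condition on the data and restrict to $\{C_\e\le M\}$. Thus for fixed $p$ all six initial conditions of~\cite{WFS} have the same limits as for $p=1$. Five of them are covered whenever $\gamma^4t\to\infty$. The packed one is then covered by Theorem~\ref{packed}, with a shift by $\kappa$. For example, if $\zeta_j=j$, then
\[
\Pb\big(x_0(t)\le\gamma t+(\gamma t)^{1/3}s\big)\longrightarrow F_{\mathrm{GOE}}(2^{2/3}s).
\]
\end{rem}

\begin{rem}
The hypotheses cannot be relaxed. Proposition~\ref{sharp} shows that $\gamma^4t\to\infty$ is necessary. By Theorem~\ref{packed}, the weaker form of (ii) is sufficient only if $\kappa\to0$. For $f(u)=u^2/T$ the supremum \eqref{limit} is infinite.
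\end{rem}

\paragraph{Conventions for the proofs.} At fixed $\e$, the right side of \eqref{lpp} vanishes as $\tau\to0$. Given half-infinite initial data, we can therefore choose $\tilde\tau_\e>0$ so small that $\tilde\kappa\to0$ and that $\tilde X_\e$ differs from the one-sided process by $o(1)$ in probability, locally uniformly. We call this a \emph{reference sequence}. For the same reason we may assume $\tau>0$. Except in Section~\ref{secSharp} we assume $\beta\to\infty$, so that
\begin{equation}\label{basic}
\tau=e^{-\beta\e},\qquad\e=e^{-\beta\kappa},\qquad\e\le1-\tau\le\beta\e,\qquad\e\kappa\to0 .
\end{equation}
A time argument which is omitted equals $1$. Finally, let $\Pi\ge0$ satisfy $1-Z\le\Pi\le(1+Z)^{-1}$, as $\Pi=D$ does. Writing $Z=e^{\beta V}$, we have for $\delta>0$
\begin{equation}\label{soft}
\Pb(V\le-\delta)-e^{-\beta\delta}\le\E\Pi\le\Pb(V\le\delta)+e^{-\beta\delta}.
\end{equation}

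\section{Identifying a limit through queues}\label{secQ}

In this section a height function is that of a half-infinite configuration, possibly shifted by a fixed multiple of $\kappa$. For $\nu>0$, let $Q_\nu h$ be the height function after applying $\sQ_{1+\nu\e}$, lowered by $\kappa$. Its limit will be the Brownian queue
\[
\cQ_\nu f(r)=\sup_{u\le r}\{f(u)+b(r)-b(u)\},
\]
where $b$ is an independent two-sided Brownian motion with variance $2$ and drift $-2\nu$. We write $Q_{\vec\nu}=Q_{\nu_k}\cdots Q_{\nu_1}$ for independent queues in series, and likewise $\cQ_{\vec\nu}$.

Let $I=(-\infty,\bar r)$ with $\bar r\le\infty$. A sequence of random height functions is \emph{regular} on $I$ if $h_\e$, or the associated $X_\e$, has the following two properties. Its one-point distributions are tight, and it is the sum of a monotone process and a process which converges in law, locally uniformly, to a continuous one.

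\begin{prop}\label{ident}
Let $h_\e$ be regular on $I$. Let $\tilde h_\e$, with its own parameters $\tilde\tau_\e$, converge in law to a continuous process $\mathfrak h$, locally uniformly on $I$. Suppose there is $\nu_0>0$ such that $Q_{\vec\nu}h_\e(r)$ and $Q_{\vec\nu}\tilde h_\e(r)$ converge in law to the same real random variable for all $r\in I$, $k\ge1$ and $\nu_1,\dots,\nu_k>\nu_0$. Then $h_\e$ and $X_\e$ converge in law to $\mathfrak h$, locally uniformly on $I$.
\end{prop}

The proof uses two lemmas. The second is a variant of the characterization theorem of~\cite{Vir}. Its proof follows the strategy there, namely time inversion together with the inversion of an intertwining.

\begin{lem}\label{lemQ}
Let $h_\e\app f$ on $I$ almost surely. Suppose that $Q_{\nu'}h_\e(r_0)$ is bounded above in probability for some $0<\nu'<\nu$ and $r_0\in I$. Then $f(u)-(2\nu'+1)|u|$ is almost surely bounded above on $(-\infty,r_0)$. Along a subsequence, on a suitable probability space, $Q_\nu h_\e\app\cQ_\nu f$ on $I$ almost surely. The convergence is pointwise at continuity points of $\cQ_\nu f$, and locally uniform if $f$ is continuous.
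\end{lem}

\begin{lem}\label{lemC}
Let $f$ be a random upper semicontinuous real function on $(-\infty,r]$ such that $f(u)-K|u|$ is bounded above, with $K>0$ deterministic. Let $\nu_0>K$. The laws of $\cQ_{\vec\nu}f(r)$, for all $k$ and all $\nu_i>\nu_0$, determine the finite-dimensional distributions of $f$ on $(-\infty,r)$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{ident}]
Pass to a subsequence and use the Skorokhod representation. We may assume that, almost surely, the continuous part converges and the monotone part converges at all rationals. Let $f$ be the sum of the limits, with the upper semicontinuous version of the monotone one. Then $h_\e\app f$; if the decomposition was for $X_\e$, use \eqref{shear}.

For all but countably many $r$, the function $f$ is almost surely continuous at $r$, and then so is $\cQ_{\vec\nu}f$. We apply Lemma~\ref{lemQ} $k$ times to both sequences. Its hypothesis holds at each step by assumption. We find that $\cQ_{\vec\nu}f(r)$ and $\cQ_{\vec\nu}\mathfrak h(r)$ have the same law. By Lemma~\ref{lemC}, with a larger $\nu_0$, the processes $f$ and $\mathfrak h$ have the same finite-dimensional distributions. Hence the monotone limit has no jumps, and the convergence is locally uniform.
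\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemQ}]
Let $S(r)$ be the signed number of services between the rescaled positions $0$ and $r$, and put $b_\e(r)=\e(2r\e^{-2}-S(r))$. We may assume that $b_\e\to b$ locally uniformly, almost surely. Write $h=h_\e$ and $h'=Q_\nu h+\kappa$. The queue length is $(h'-h)/\e$. The function $h'-b_\e$ increases by $\e$ at each unused service and is otherwise constant.

\emph{Lower bound.} Condition on the input and the service times, and let $c<\sup_{u<r}(f-b)(u)$. If $\kappa\to0$, then $h'\ge h$ and monotonicity give $(h'-b_\e)(r)\ge c$ for small $\e$. Otherwise there is an interval $J$ to the left of $r$ on which $h-b_\e\ge c$. It contains $n_J\asymp\e^{-2}$ services. At a service, $V=e^{\beta(h'-b_\e)}$ is multiplied by $1/\tau$ with probability $e^{\beta(h-b_\e)}/V$. So its expected increment is at least $(1/\tau-1)e^{\beta c}$ for each service in $J$. Stop $V$ when it first exceeds $w=e^{\beta(c+\kappa-\delta)}$. Optional stopping and \eqref{basic} give
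\[
\Pb(V(r)\le w)\le\frac{w}{(1-\tau)\,n_Je^{\beta c}}\le Ce^{-\beta\delta}.
\]
In both cases, in probability,
\begin{equation}\label{lower}
Q_\nu h(r)\ge b(r)+\sup_{u<r}(f-b)(u)-o(1).
\end{equation}
Applied to $\nu'$ and $r_0$, this proves the growth bound on $f$.

\emph{Upper bound.} Define $b^+_\e$ like $b_\e$, but count only the services with mark above $\e e^{-\beta\delta}$. Then $b^+_\e-b_\e\to0$ locally uniformly in probability. Such a service can be unused only if $h'-h<\kappa+\delta$. Looking at the last unused one in $[-R,r)$ gives
\begin{equation}\label{upper}
(Q_\nu h-b_\e^+)(r)\le\max\Big\{(Q_\nu h-b_\e^+)(-R),\ \delta+\e+\sup_{-R\le u\le r}(h-b^+_\e)(u)\Big\}.
\end{equation}
Obtain the services of $Q_{\nu'}$ by thinning, and let $b'_\e$ be the corresponding process. Then $Q_\nu h\le Q_{\nu'}h$, so the first term in the maximum is at most
\[
(Q_{\nu'}h-b'_\e)(r_0)+(b_\e'-b_\e^+)(-R).
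\]
The first summand is bounded above in probability, and the second tends to $-2(\nu-\nu')R$. Letting $R\to\infty$ and $\delta\to0$ we get $Q_\nu h(r)\le\cQ_\nu f(r)+o(1)$ in probability.

Along a subsequence, this bound and \eqref{lower} hold almost surely for all rational $r$. The remaining claims follow, because $Q_\nu h-b_\e$ is nondecreasing and $\cQ_\nu f-b$ is nondecreasing and right-continuous.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemC}]
Let $H$ be a $k\times k$ Hermitian Brownian motion with $\E|H_{ij}(v)|^2=v$. We use three known facts.
\begin{itemize}
\item[(H1)] If the $B_i$ have drifts $\lambda_i$, the process $Y_{1,k}(v)$ has the law of $\lambda_{\max}(H(v)+v\operatorname{diag}\lambda)$, see~\cite{OC,BBO}.
\item[(H2)] Let $(\lambda^n_i)_{i\le n\le k}$ be uniform on the set $\mathrm{GT}(\lambda)$ of Gelfand-Tsetlin patterns with top row $\lambda_1<\dots<\lambda_k$. Start the one-sided system from the edge $\zeta_n=\lambda^n_n$. Then the process $x_k(v)$ has the law of $\lambda_{\max}(H(v)+\operatorname{diag}\lambda)$, see~\cite{War,AOW}.
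\item[(H3)] As $k\to\infty$, $\lambda_{\max}(H(1))-2\sqrt k\to0$ in probability. It exceeds $\delta\in(0,1)$ with probability at most $Ce^{-ck^{1/4}\delta^{3/2}}$, see~\cite{LR}.
\end{itemize}

\emph{Step 1.} Put $g(v)=f(r-v/2)$ and $\lambda=-\vec\nu$. Then $\cQ_{\vec\nu}f(r)$ has the law of $\sup_{v\ge0}\{g(v)+Y_{1,k}(v)\}$, with drifts $\lambda$. Now let the drifts be zero. For $\zeta_1\le\dots\le\zeta_k<-\nu_0$ and bounded continuous $\chi$ define
\[
\hat x^\zeta(v)=v\max_l\{\zeta_l+Y_{l,k}(1/v)\},\qquad\Phi(\zeta)=\E\chi\Big(\sup_{v\ge0}\{g(v)+\hat x^\zeta(v)\}\Big),
\]
with $\hat x^\zeta(0)=0$. The function $\Phi$ is continuous by the growth bound. The process $vH(1/v)$ has the law of $H(v)$. So (H1) and (H2) show that the given laws determine
\[
\int_{\mathrm{GT}(\lambda)}\Phi(\lambda^1_1,\dots,\lambda^k_k),\qquad\lambda_1<\dots<\lambda_k<-\nu_0 .
\]
The row below the top ranges over $\prod_i[\lambda_i,\lambda_{i+1}]$. Applying $-\partial_{\lambda_1},\dots,-\partial_{\lambda_{k-1}}$ in this order therefore gives the integral of $\Phi(\,\cdot\,,\lambda_k)$ over $\mathrm{GT}(\lambda_1,\dots,\lambda_{k-1})$. By iteration and continuity, $\Phi$ itself is determined.

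\emph{Step 2.} Let $\Gamma_n(v)$ be the largest eigenvalue of $H(v)$ in dimension $n$. For each $\delta>0$, with probability tending to one,
\begin{equation}\label{unif}
\Gamma_n(v)\le2\sqrt{nv}+\delta(1+v)\qquad\text{for all }v\ge0 .
\end{equation}
By time inversion it suffices to consider $v\le1$. On a grid of mesh $n^{-3}$ use (H3) and scaling. Between grid points, with high probability no entry of $H$ moves by more than $n^{-3/2}\log n$, so $\Gamma_n$ moves by at most $n^{-1/2}\log n$.

Fix $0<v_1<\dots<v_m$ and $c_1,\dots,c_m\in\R$. For large $M$ set
\[
n_i=\lfloor(M+c_i)^2/v_i\rfloor,\qquad z_i=-(M+c_i)/v_i,\qquad n_{m+1}=0 .
\]
Then $n_1>\dots>n_m$ and $z_1<\dots<z_m<-\nu_0$. Take $k=n_1$ and $\zeta_l=z_i$ for $k-n_i<l\le k-n_{i+1}$. Now $\hat x^\zeta$ is the maximum of $m$ processes, the $i$-th being distributed as $z_iv+\Gamma_{n_i}(v)$. We have
\[
z_iv+2\sqrt{n_iv}\le(M+c_i)\big(1-(1-\sqrt{v/v_i})^2\big),
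\]
with equality up to $O(1/M)$ at $v=v_i$. Outside a neighbourhood of $v_i$ the square is at least a constant times $1+v$. We use \eqref{unif}, the growth bound and upper semicontinuity for an upper bound, and (H3) at $v=v_i$ for a lower bound. This gives, in probability as $M\to\infty$,
\[
\sup_{v\ge0}\{g(v)+\hat x^\zeta(v)\}-M\longrightarrow\max_i\{g(v_i)+c_i\}.
\]
Thus $\Pb(g(v_i)\le-c_i\text{ for all }i)$ is determined.
\end{proof}

\section{Packed initial conditions}\label{secPacked}

We first give a one-point formula for the packed configuration after it has passed through $k\ge0$ queues. As usual, $(a;\tau)_n=\prod_{0\le i<n}(1-a\tau^i)$.

\begin{prop}\label{det}
Let $x(0)=\sQ_{\mu_k}\cdots\sQ_{\mu_1}\zeta^\pk$, $N=N_{x(t)}(s)$, and
\[
G(w)=e^{\gamma tw^2/2-sw}\prod_{l=1}^k\frac1{(w/\mu_l;\tau)_\infty}.
\]
There is a determinantal point process $\mathcal X$ on $\Z_{\ge0}$ with correlation kernel
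\begin{equation}\label{kernel}
K(i,j)=\frac1{(2\pi\I)^2}\oint\D z\int\D w\,\frac{G(w)w^j}{G(z)z^{i+1}}\frac1{w-z}.
\end{equation}
Here $z$ runs over a circle around $0$ and $w$ over an upward vertical line, with $|z|<\operatorname{Re}w<\min_l\mu_l$. For all real $m$,
\begin{equation}\label{match}
\E\prod_{j\ge N}\frac1{1+\tau^{j-m}}=\E\prod_{j\in\mathcal X}\frac1{1+\tau^{j-m}} .
\end{equation}
\end{prop}

Identities of this form go back to Borodin~\cite{Bor}. For $k=0$, $\mathcal X$ is the discrete Hermite ensemble, which Borodin and Olshanski~\cite{BO} found in the ASEP. Related ASEP formulas with $k$ parameters are analyzed in~\cite{AB}. The proposition leads to the following limit theorem.

\begin{thm}\label{packed}
Assume $\gamma^4t\to\infty$. For packed initial conditions, $X_\e+\kappa$ and $h_\e+\kappa$ converge in law to $\cA$, locally uniformly.
\end{thm}

\subsection{Determinantal structure}

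We compute $\tau$-binomial moments by the Bethe ansatz, in the manner of~\cite{BCS,SS}.

\begin{lem}\label{moments}
In the setting of Proposition~\ref{det}, with all integrals over $\operatorname{Re}w_a=-1$,
\begin{equation}\label{mom}
\tau^{\binom n2}\,\E\binom Nn_\tau=\frac1{n!}\int\det_{1\le a,b\le n}\Big[\frac1{\tau w_b-w_a}\Big]\prod_{a=1}^n\frac{G(w_a)}{G(\tau w_a)}\frac{\D w_a}{2\pi\I}.
\end{equation}
\end{lem}

\begin{proof}
Consider first particles with labels $1,\dots,M$. For $S=\{j_1<\dots<j_n\}$ let $\|S\|=\sum_a(j_a-a)$, so that $\sum_{S\subset\{1,\dots,N\}}\tau^{\|S\|}=\binom Nn_\tau$. Define
\[
U^F(x)=\sum_{|S|=n}\tau^{\|S\|}\int\prod_{a<b}\frac{w_b-w_a}{w_b-\tau w_a}\prod_{a=1}^nF(w_a)e^{w_a(x_{j_a}-s)}\frac{\D w_a}{2\pi\I(-w_a)} .
\]
We use the following \emph{exchange rule}. If the one-variable factors for $w_a$ and $w_{a+1}$ agree, then inserting $w_{a+1}-\tau w_a$ makes the integrand antisymmetric, and the integral vanishes.

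\emph{Step 1: the dynamics.} Let $F=e^{tw^2/2}$. Then $U^F$ solves the heat equation. Moreover $(\partial_{j+1}-\tau\partial_j)U^F=0$ when $x_j=x_{j+1}$. For sets containing both labels this is the exchange rule. Sets containing exactly one of them cancel in pairs, since their weights differ by a factor $\tau$.

We claim that for ordered $x$ the integral belonging to $S$ equals
\begin{equation}\label{init}
\mathbf 1_{x_{j_n}<s}+O\Big(\sum_ae^{-c|x_{j_a}-s|/\sqrt t}\Big)
\end{equation}
uniformly in $t$ and $x$. The common contour may be any vertical line in the left half-plane, so by scaling we take $t=1$. Suppose that exactly $l$ of the $x_{j_a}$ are less than $s$. Move $w_1,\dots,w_l$ in this order to lines $\operatorname{Re}w_a=R_a>0$ with $R_{a+1}<\tau R_a$. Only the poles $w_a=0$ are crossed. The term in which all $n$ residues are taken occurs only for $l=n$, and it equals $1$. In every other term some integration remains, and each remaining exponential is at most $e^{-c|x_{j_a}-s|}$. This proves \eqref{init}.

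Thus $U^F$ is bounded and tends to $\binom{N_x(s)}n_\tau$ as $t\to0$, unless some $x_j=s$. In It\^o's formula the local time terms vanish by the boundary condition. Since the positions have no atoms, we obtain $\E\binom{N_{x(t)}(s)}n_\tau=U^F(x(0))$.

\emph{Step 2: one queue.} Let $c=(1-\tau)\mu$. We show
\begin{equation}\label{pieri}
\E U^F(\sQ_\mu\zeta)=U^{\tilde F}(\zeta),\qquad\tilde F(w)=F(w)\frac c{c-w}.
\end{equation}
Observe the queue at time $v$. In $U^F$ replace $e^{wx_j}$ by $e^{wy_j}$ if customer $j$ has left at time $y_j\le v$, and by $\frac c{c-w}e^{w\max(v,\zeta_j)}$ otherwise. This bounded process starts at $U^{\tilde F}(\zeta)$ and ends at $U^F(\sQ_\mu\zeta)$. It suffices to show that its drift vanishes.

Let $\ell$ customers be waiting. Group the sets $S$ by the number $i$ of their waiting members and by their remaining members. Within a group all integrals agree. Let $w_d,\dots,w_{d+i-1}$ be the variables of the waiting members. The derivative in $v$ inserts their sum, which by the exchange rule may be replaced by $\frac{1-\tau^i}{1-\tau}w_d$. Departures occur at rate $\mu(1-\tau^\ell)$. A departure inserts $\frac{c-w_d}c-1=-w_d/c$ for those $S$ which contain the first waiting customer. These sets carry the fraction $\binom{\ell-1}{i-1}_\tau/\binom\ell i_\tau=\frac{1-\tau^i}{1-\tau^\ell}$ of the weight of the group. The two contributions cancel, which proves \eqref{pieri}.

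\emph{Step 3.} Apply \eqref{pieri} $k$ times, start from $M$ particles at $0$, and let $M\to\infty$. The sum over $S$ gives $\binom Mn_\tau\to1/(\tau;\tau)_n$. By~\cite[III.(1.4)]{Mac} and Cauchy's determinant,
\[
\tau^{\binom n2}\sum_{\sigma\in\mathcal S_n}\prod_{a<b}\frac{w_{\sigma(b)}-w_{\sigma(a)}}{w_{\sigma(b)}-\tau w_{\sigma(a)}}\prod_a\frac1{-w_a}=(\tau;\tau)_n\det\Big[\frac1{\tau w_b-w_a}\Big].
\]
Symmetrize the integrand and substitute $w\to(1-\tau)w$. Since $(1-\tau)^2=\gamma(1-\tau^2)$, the one-variable factor becomes $G(w)/G(\tau w)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{det}]
By Brownian scaling, which only conjugates $K$, let $\gamma t=1$. For $v\ge0$ define $\phi_j$ and $\psi_j$ by
\[
\frac{e^{-vz}}{G(z)}=\sum_{j\ge0}\phi_j(v)z^j,\qquad\psi_j(v)=\frac1{2\pi\I}\int_{\operatorname{Re}w=-1}\D w\,G(w)e^{vw}w^j .
\]
For small $\delta>0$ we have $|e^{-vz}/G(z)|\le C\exp(\frac{v^2}{4+4\delta}+(\frac12+2\delta)|z|^2)$. On $\operatorname{Re}w=-v/2$ we have $|G(w)e^{vw}|\le\exp(-\frac{v^2}4+\frac{sv}2-\frac{|w|^2}2)$. Using the circle $|z|^2=j$ and this line, we get
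\[
|\phi_j(v)|\le C(e/j)^{j/2}e^{2\delta j+v^2/(4+4\delta)},\qquad|\psi_j(v)|\le C(j/e)^{j/2}e^{2\delta j-v^2/4+sv/2}.
\]
For $\tau e^{4\delta}<1$ these bounds justify the following interchanges. Insert $(\tau w_b-w_a)^{-1}=\int_0^\infty e^{v(w_a-\tau w_b)}\D v$ into \eqref{mom} and integrate over the $w_a$. The right side becomes
\begin{equation}\label{sumK}
\frac1{n!}\int_{\R_+^n}\D\vec v\,\det\Big[\sum_j\tau^j\phi_j(v_a)\psi_j(v_b)\Big]=\frac1{n!}\sum_{j_1,\dots,j_n\ge0}\tau^{j_1+\dots+j_n}\det[\bar K(j_a,j_b)],
\end{equation}
where
\[
\bar K(i,j)=\int_0^\infty\phi_i\psi_j\,\D v=\frac1{(2\pi\I)^2}\oint_{|z|=1/2}\D z\int_{\operatorname{Re}w=-1}\D w\,\frac{G(w)w^j}{G(z)z^{i+1}}\frac1{z-w}.
\]
Moving the line across the circle shows that $\bar K(i,j)=\delta_{ij}-K(i,j)$.

Next we show that $K$ is the kernel of a genuine point process. For large $L$ replace $G$ by
\[
G_L(w)=e^{-(s+\sqrt L)w}(1-w/\sqrt L)^{-L}\prod_l\frac1{(w/\mu_l;\tau)_L}=e^{-s'w}\prod_{l=1}^M\frac1{1-w/a_l},
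\]
with $s'>0$ and $a_l>0$. On $\operatorname{Re}w=-1$, $G_L$ decays faster than any given power of $|w|$, uniformly in large $L$. So $\bar K_L(i,j)\to\bar K(i,j)$ for fixed $i,j$. Close the $w$ contour to the right and move the $z$ circle outside it. This gives
\[
\delta_{ij}-\bar K_L(i,j)=\frac1{(2\pi\I)^2}\oint\oint_{|z|>|w|>\max a_l}\frac{G_L(w)w^j}{G_L(z)z^{i+1}}\frac{\D z\,\D w}{z-w}.
\]
By Okounkov's theorem~\cite{Ok}, the right side is the correlation kernel of $\{\lambda_l+M-l\}_{l\le M}$ under the Schur measure with variables $a_1,\dots,a_M$ and Plancherel parameter $s'$. On a discrete set, an entrywise limit of correlation kernels is a correlation kernel. Hence $\mathcal X$ exists, and its complement has kernel $\bar K$.

Multiply \eqref{sumK} by $\tau^{-mn}$ and sum over $n$. The $\tau$-binomial theorem gives
\[
\E\prod_{0\le j<N}(1+\tau^{j-m})=\E\prod_{j\ge0,\,j\notin\mathcal X}(1+\tau^{j-m}).
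\]
Dividing by the product over all $j\ge0$ yields \eqref{match}.
\end{proof}

\subsection{Asymptotic analysis}

The limits below are the distributions of Baik, Ben Arous and P\'ech\'e~\cite{BBP}. What matters for us is that they do not depend on the sequence $\tau_\e$.

\begin{prop}\label{BBP}
Let $h_\e$ come from packed initial conditions.
\begin{itemize}
\item[(a)] Let $k\ge0$, $r_\e\to r$, and $\nu_l>\max(r+1,0)$ for all $l$. Then $Q_{\vec\nu}(h_\e+\kappa)(r_\e)$ converges in law to a real random variable whose law depends only on $r$ and $\vec\nu$.
\item[(b)] There is $C$ such that $\Pb(Q_2(h_\e+\kappa)(0)>a)\le Ce^{-a}$ for all $a\ge0$, $\e\le1/C$ and $\beta\ge C$.
\end{itemize}
\end{prop}

\begin{proof}
By Proposition~\ref{alg}(a) the queues may be applied at time zero. Scaling space by $1+r_\e\e$ and time by its square reduces (a) to $r_\e=0$. The height is then shifted by $-r^2$, and $\nu_l$ is replaced by a sequence converging to $\nu_l-r$. So let $s=2\theta$ and $\mu_l=1+\nu_l\e$, with $\nu_l$ converging to limits larger than $1$.

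For $i\ge1$ set $d_{li}=\tau^i/(\mu_l-\tau^i)$, and let $\sigma=\sum_{l,i}d_{li}$. Then $\e d_{li}\le1/(i\beta)$. Comparison with an integral and \eqref{basic} give
\begin{equation}\label{sigma}
\e\sigma=-\frac1\beta\sum_l\log(1-\tau/\mu_l)+O(1/\beta)=k\kappa+o(1),\qquad\e^2\sum_{l,i}d_{li}(1+d_{li})\to0 .
\end{equation}
Write $j=\theta-\sigma+\xi_j/\e$. Up to a constant factor,
\[
G(w)w^j=\frac{e^{\theta\varphi(w)}w^{\xi_j/\e}}{P(w)\prod_l(\mu_l-w)},\qquad P(w)=w^\sigma\prod_{l,i}\big(1-d_{li}(w-1)\big),
\]
where $\varphi(w)=\frac12(w^2-1)-2(w-1)+\log w=\frac13(w-1)^3+O((w-1)^4)$. By \eqref{sigma}, $P(1+\e W)\to1$ for bounded $W$.

In \eqref{kernel} choose $w=1+\e+\I y$ and $z=(1-\e)e^{\I\alpha}$, $|\alpha|\le\pi$. For small $\e$,
\[
\theta\operatorname{Re}\big(\varphi(w)-\varphi(1+\e)\big)\le-\tfrac34\e^{-2}y^2,\qquad\theta\operatorname{Re}\big(\varphi(z)-\varphi(1-\e)\big)\ge\e^{-2}(1-\cos\alpha).
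\]
Estimating factor by factor, we also have
\[
|P(w)|\ge P(1+\e),\qquad|P(z)|\le P(1-\e)\exp\Big((1-\cos\alpha)\sum_{l,i}d_{li}(1+d_{li})\Big).
\]
Finally $|w-z|\ge2\e$, and $|w|^{\xi/\e}\le(1+\e)^{\xi/\e}\exp(\frac12\e^{-2}y^2)$ for $\xi\le1/\e$. So the integrand has Gaussian decay in $y/\e$ and $\alpha/\e$. It follows that
\begin{equation}\label{Kbound}
|K(i,j)|\le C\e\,\omega(\xi_i)\omega(\xi_j)\quad\text{for }\xi_i,\xi_j\le1/\e,\qquad\omega(\xi)=\max(e^{\xi/2},e^{2\xi}).
\end{equation}
By dominated convergence, if $\xi_i\to\xi$ and $\xi_j\to\xi'$, then $\e^{-1}K(i,j)$ tends to
\[
K_{\vec\nu}(\xi,\xi')=\frac1{(2\pi\I)^2}\int_{-1+\I\R}\D Z\int_{1+\I\R}\D W\,\frac{e^{W^3/3+\xi'W}}{e^{Z^3/3+\xi Z}}\frac1{W-Z}\prod_l\frac{\nu_l-Z}{\nu_l-W}.
\]

Take $m=\theta-\sigma-a/\e$ in \eqref{match}. The right side is $\E\prod_{j\in\mathcal X}(1-\chi_j)$ with $\chi_j=(1+e^{\beta(\xi_j+a)})^{-1}$. Since $\mathcal X$ is a genuine point process, dropping the factors with $\xi_j>1/\e$ changes this by at most
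\begin{equation}\label{drop}
\sum_{\xi_j>1/\e}\chi_j\le\e^{-1}e^{-\beta(1/\e+a)} .
\end{equation}
What remains is a Fredholm series. For $\beta\ge5$ we have $\chi_j\le\min(1,e^{-5(\xi_j+a)})$. By \eqref{Kbound} and Hadamard's bound the series converges to
\[
F(a)=\det(1-K_{\vec\nu})_{L^2(-\infty,-a)} .
\]
This function is continuous and $F(\infty)=1$.

On the left side of \eqref{match} we use \eqref{soft} with $Z=\tau^{N-m}/(1-\tau)$. By \eqref{basic} and \eqref{sigma},
\[
\beta^{-1}\log Z=Q_{\vec\nu}(h_\e+\kappa)(0)-a+o(1),
\]
with a deterministic error. So the distribution functions converge to $F$. For a reference sequence, $Q_{\vec\nu}\tilde h_\e\ge\tilde h_\e-k\tilde\kappa$ is bounded below in probability by \eqref{DOV}. Hence $F(-\infty)=0$, which proves (a).

For (b), the left side of \eqref{match} is at most $1-\frac12\Pb(Z\ge1)$. The right side is at least $1-\sum_j\chi_jK(j,j)$. This sum is $O(e^{-a})$ by \eqref{Kbound} and \eqref{drop}.
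\end{proof}

\begin{proof}[Proof of Theorem~\ref{packed}]
Fix $\nu>2$ and let $I=(-\infty,\nu-1)$. For a reference sequence, $\tilde h_\e\to\cA$ by \eqref{DOV}. By Lemma~\ref{lemQ} and Proposition~\ref{BBP}, also $Q_\nu\tilde h_\e\to\cQ_\nu\cA$ locally uniformly.

The process $Q_\nu(h_\e+\kappa)$ is $b_\e$ plus a nondecreasing process, and it is tight at each point of $I$. So it is regular on $I$. By Propositions~\ref{ident} and~\ref{BBP} it converges there to $\cQ_\nu\cA$, locally uniformly. By Proposition~\ref{alg}(a) it is the height function for half-Poisson data of density $1+\nu\e$. Let $X^\nu_\e$ denote the rescaled positions for these data.

The initial half-Poisson gaps are at least the packed ones. By Lemma~\ref{attr}, $X_\e^\nu-X_\e$ is nondecreasing when both are driven by the same noise. Moreover $X_\e(r)+\kappa$ is tight, by \eqref{shear} and Proposition~\ref{BBP} with $k=0$. Thus $h_\e+\kappa$ is regular on $I$. A second application of Propositions~\ref{ident} and~\ref{BBP} gives the convergence on $I$, and $\nu$ was arbitrary.
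\end{proof}

\section{More general initial conditions and their asymptotics}\label{secGen}

Duality turns Theorem~\ref{packed} into a one-point limit for arbitrary data. Commutation with the queues then upgrades it to a limit of processes.

\subsection{One-point distributions}

\begin{prop}\label{one}
Let the initial data be half-infinite and satisfy the hypotheses of Theorem~\ref{main} with $T=1$. If $r_\e\to r$, then $h_\e(r_\e)$ converges in law to $\sup_u\{f(u)+\cA(r-u)\}$.
\end{prop}

We truncate the data as follows. The configuration $\zeta^R\le\zeta$ is obtained by sending the entries below $-2R\e^{-2}$ to $-\infty$ and moving the entries above $2R\e^{-2}$ to that point. Its height function agrees with that of $\zeta$ on $[-R,R]$. Let $f^R$ equal $f$ on $[-R,R]$ and $-\infty$ elsewhere. We always take $R$ large, and such that $f(\pm R)$ is the upper limit of $f$ from inside the interval. This excludes only countably many values, and it ensures $h^R_\e(\cdot,0)\app f^R$.

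For fixed $a\in\R$, let $y$ be the dual system with
\[
y_j(0)=2\theta\quad\text{for }j\le m=\lfloor\theta-(a+\kappa)/\e\rfloor .
\]
Put $t=\theta/\gamma$. By \eqref{basic}, for any initial condition,
\begin{equation}\label{Zleft}
Z(x(t),y(0))=e^{\beta(h_\e(0)-a-o(1))}
\end{equation}
with a deterministic $o(1)\ge0$. The effect of the truncation is controlled by the next lemma.

\begin{lem}\label{loc}
Under the hypotheses of Proposition~\ref{one},
\[
\lim_{R\to\infty}\limsup_{\e\to0}\big|\E D(\zeta^R,y(t))-\E D(\zeta,y(t))\big|=0 .
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{one}]
By translating positions and labels we may assume $r_\e=0$. The particles $2\theta-y_{m+1-i}(t)$, $i\ge1$, form a system with packed initial condition. By Theorem~\ref{packed} we may assume that its height function plus $\kappa$ converges to $\cA$ locally uniformly, almost surely. If $y_j(t)=2u\e^{-2}$ with $u$ bounded, then the definitions and \eqref{basic} give
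\[
\tau^{N_{\zeta^R}(y_j(t))-j+1}=\e^2\exp\beta\big(h_\e^R(u,0)+\cA(-u)-a+o(1)\big).
\]
An interval $J$ of values of $u$ contains $(2|J|+o(1))\e^{-2}$ dual particles. The terms with $u>R$ vanish. Those with $u<-R$ form a geometric series, whose sum is at most $1/\e$ times its largest term. Definition~\ref{defApp} now gives
\begin{equation}\label{Zright}
\beta^{-1}\log Z(\zeta^R,y(t))\longrightarrow\sup_u\{f^R(u)+\cA(-u)\}-a .
\end{equation}
Indeed, the upper bound follows from (i), and the lower bound follows by summing over the interval in (ii). If $\kappa\to0$, one term suffices because $\e^2=e^{-2\beta\kappa}$. In that case take the last dual particle to the left of a point where $h_\e(\cdot,0)$ is large, and use that $N_{\zeta^R}$ is nondecreasing.

Apply \eqref{soft} to both sides of Proposition~\ref{alg}(b). The claim follows from \eqref{Zleft}, \eqref{Zright} and Lemma~\ref{loc} as $R\to\infty$.
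\end{proof}

\begin{proof}[Proof of Lemma~\ref{loc}]
Clearly $D(\zeta^R,y)\ge D(\zeta,y)$. For the other direction we use a union bound. Suppose that at every point $N_\zeta\ge N_{\zeta^i}$ for some $i$. Comparing factor by factor gives $D(\zeta,y)\ge\prod_iD(\zeta^i,y)$, and hence
\begin{equation}\label{union}
1-D(\zeta,y)\le\sum_i\big(1-D(\zeta^i,y)\big).
\end{equation}
So we have to cover the initial height function by other height functions. On $[-R,R]$ we use $\zeta^R$. By duality and \eqref{Zleft}, any further configuration $\zeta^i$ contributes
\begin{equation}\label{cost}
1-\E D(\zeta^i,y(t))\le\E\min\big(1,e^{\beta(h_\e^i(0)-a)}\big).
\end{equation}

Choose $\alpha\in(0,1)$ with $2\alpha-c\alpha^2>1$. By \eqref{growth}, $N_\zeta\ge n_0=\lfloor(2\alpha-c\alpha^2)\theta-C/\e\rfloor$ on $[2\alpha\theta,\infty)$. So the region $r\ge\alpha/\e$ is covered by the empty configuration with counting function $n_0$. For it $h_\e(0)=\e(\theta-n_0)\to-\infty$, and \eqref{cost} tends to zero.

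For the remaining region choose $c'\in(c,1)$ and $\eta>0$ with $c'-4\eta>c(1+\eta)^2$. Let $u$ run over the points $\pm R(1+\eta)^i$, $i\ge0$, with $u\le\alpha/\e$. The intervals $[u,u+\eta|u|]$ cover that region. Put $\rho=1-u\e$, so that $1-\alpha\le\rho\le|u|$. Let $\zeta^u$ be a Poisson process on $(2u\e^{-2},\infty)$ with density
\[
\mu=\rho\,(1+2\e\rho^{-2/3}),
\]
labelled so that its height at $u$ lies in $[c'u^2,c'u^2+\e)$.

To the right of $u$ this height function has drift $2u-4\rho^{1/3}$ and variance $2\mu$ per unit length. For large $R$ these are bounded in absolute value by $3|u|$ and $4|u|$. By Kolmogorov's inequality, the height stays above $(c'-4\eta)u^2$ on $[u,u+\eta|u|]$, except with probability $4/(\eta u^2)$. By \eqref{growth} it then covers $h_\e(\cdot,0)$ on this interval. Thus \eqref{union} applies outside an event of probability $O(R^{-2})$.

Scale space by $\rho$ and time by $\rho^2$. This turns $\zeta^u$ into the half-Poisson system of Proposition~\ref{BBP}(b), with $\e$ replaced by $\e\rho^{-2/3}\le\e(1-\alpha)^{-2/3}$. Therefore
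\[
h^u_\e(0)\le-(1-c')u^2+\e+\rho^{2/3}\xi,\qquad\Pb(\xi>v)\le Ce^{-v}.
\]
Hence \eqref{cost} is at most $Ce^{-(1-c')|u|/2}$. The sum over $u$ tends to zero as $R\to\infty$.
\end{proof}

\subsection{Convergence at a fixed time}

\begin{proof}[Proof of Theorem~\ref{main} for one initial condition and one time]
Replacing $\e$ by $\e T^{-1/3}$, we may take $T=1$. We may also assume that the data are half-infinite. Otherwise we delete the labels below a cutoff, chosen so far to the left that $\arctan X_\e$ changes by $o(1)$ in probability, uniformly on $|r|\le1/\e$. This preserves the hypotheses.

\emph{Step 1: truncated data.} The lowest label of $\zeta^R$ is $O(\e^{-2})$. Compare $\zeta^R$ with a packed configuration having the same lowest label. By Lemma~\ref{attr}, the difference of the rescaled positions is nondecreasing. By Theorem~\ref{packed}, the packed positions converge along subsequences after centering. By Proposition~\ref{one} and \eqref{shear}, $X^R_\e(r)$ is tight. So $h_\e^R$ is regular on $\R$ along subsequences.

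Let $\nu_1,\dots,\nu_k>1$. By Proposition~\ref{alg}(a), $Q_{\vec\nu}h^R_\e$ has the law of the evolution of the initial height function $Q_{\vec\nu}h^R_\e(\cdot,0)$. The shift $k\kappa$ is absorbed, up to $\e$, by relabelling the particles.

We check that these data grow at most linearly. Letting the left endpoint in \eqref{upper} tend to $-\infty$, with $\delta=1$, gives
\[
Q_\nu h(r)\le2+\sup_{u\le r}\{h(u)+b^+_\e(r)-b^+_\e(u)\}.
\]
Fix $\eta=1/(2k)$. Doob's inequality on dyadic intervals gives
\[
b_\e^+(r)-b_\e^+(u)\le C_\e+\eta(|r|+|u|)-\nu(r-u),\qquad u\le r,
\]
with $C_\e$ tight. Hence a bound $h\le C_\e+K|r|$ with $K+\eta\le1<\nu$ implies $Q_\nu h\le C'_\e+(K+2\eta)|r|$. Initially it holds with $K=0$. So the growth stays linear through all $k$ queues, and the hypothesis of Lemma~\ref{lemQ} holds at each step.

Lemma~\ref{lemQ} and Proposition~\ref{one}, used as in Remark~\ref{random}, now give
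\[
Q_{\vec\nu}h_\e^R(r)\longrightarrow\sup_u\{\cQ_{\vec\nu}f^R(u)+\cA(r-u)\}\quad\text{in law}.
\]
This limit is the same for a reference sequence. For the latter, \eqref{DOV} and the one-sided formula show that $\tilde h_\e^R$ converges locally uniformly to
\[
\mathfrak h^R(r)=\sup_u\{f^R(u)+\cL(u,0;r,1)\}.
\]
Here the labels $l>l_1=\lceil2(R+1)\e^{-2}\rceil$ do not contribute, since $\zeta^R_l+Y_{l,n}\le2R\e^{-2}+Y_{l_1,n}$. By Proposition~\ref{ident}, $X^R_\e\to\mathfrak h^R$ in law, locally uniformly.

\emph{Step 2: removing the truncation.} Let $X'_\e$ belong to the data truncated on the left only. By Lemma~\ref{attr}, $X_\e-X'_\e$ is nonnegative and nonincreasing, and $X'_\e-X_\e^R$ is nonnegative and nondecreasing. Thus for $|r|\le A$,
\[
0\le(X_\e-X_\e^R)(r)\le(X_\e-X_\e^R)(-A)+(X_\e-X^R_\e)(A).
\]
By Proposition~\ref{one}, $X_\e(\pm A)$ and $X_\e^R(\pm A)$ have the same limit law as $\e\to0$ and then $R\to\infty$. Since they are ordered, their difference tends to zero in probability in this double limit. By the parabolic decay of $\cL$, $\mathfrak h^R$ converges locally uniformly to \eqref{limit}. This proves the claim for $X_\e$, and \eqref{shear} gives it for $h_\e$.
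\end{proof}

\subsection{Joint convergence and the directed landscape}

For the joint statement, and only there, we use the characterization of Dauvergne and Zhang. Let $\mathrm{NW}$ be the set of functions which take rational values on a nonempty finite set of rationals and equal $-\infty$ elsewhere.

\begin{thm}[{\cite[Theorem 1.2 and the remark following it]{DZ}}]\label{DZ}
Let $\cK_{S,T}f$ be random upper semicontinuous functions, indexed by $f\in\mathrm{NW}$ and by $S\le T$ in a countable dense set of times. Suppose that
\begin{itemize}
\item[(1)] $\cK_{S,T}f$ has the law of $\sup_u\{f(u)+\cL(u,S;\cdot,T)\}$, and $\cK_{S,S}f=f$;
\item[(2)] the operators for disjoint time intervals are independent;
\item[(3)] if $S\le S'<T$ and $g\le\cK_{S,S'}f$ with $g\in\mathrm{NW}$, then $\cK_{S',T}g\le\cK_{S,T}f$;
\item[(4)] $\cK_{S,T}(f+c)=\cK_{S,T}f+c$ for rational $c$.
\end{itemize}
Then there is one directed landscape for which the identity in (1) holds almost surely for all $f$ and $S<T$.
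\end{thm}

\begin{proof}[End of the proof of Theorem~\ref{main}]
As before the data may be taken half-infinite. Use two-sided Brownian motions, and a countable dense set of times containing $0$ and the given times. For $f\in\mathrm{NW}$ and rational $\delta>0$ let $f^\delta(r)=\max_{|u-r|\le\delta}f(u)$. At rescaled time $S$ start the smallest configuration with $X_\e(\cdot,S)\ge f^\delta$. We call it a plateau configuration. The fixed time result applies to it.

Along a subsequence, all these evolutions and those in the theorem converge jointly. Denote the limits of the former by $\cK^\delta_{S,T}f$. They decrease as $\delta\downarrow0$, and we let $\cK_{S,T}f$ be the limit. Properties (1), (2) and (4) are immediate.

For (3), the case $S=S'$ is Lemma~\ref{attr}. Let $S<S'$, $g\le\cK_{S,S'}f$, and let $\delta,\eta>0$ be rational. By continuity there is $\delta'$ such that $g^{\delta'}-\eta<\cK^\delta_{S,S'}f$. For small $\e$, the system started from $f^\delta$ then lies above the plateau configuration of $g^{\delta'}-\eta$ at time $S'$. Lemma~\ref{attr} gives $\cK^{\delta'}_{S',T}g-\eta\le\cK^\delta_{S,T}f$, and (3) follows. Let $\cL$ be the landscape given by Theorem~\ref{DZ}.

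Let $\mathfrak h$ be the limit at time $T$ for data with profile $f$. We know its law. As in~\cite{ACH2}, it therefore suffices to show that $\mathfrak h$ is bounded below by \eqref{limit}. Let $c<f(u)$ be rational. Under the strong form of Definition~\ref{defApp}(ii), the data lie above a plateau of height $c$ around a rational $u'$ arbitrarily close to $u$. Hence $\mathfrak h\ge c+\cL(u',0;\cdot,T)$, and the bound follows by continuity of $\cL$. In particular, $\cK^\delta_{0,T}f$ is given by \eqref{limit} with profile $f^\delta$.

Under the weak form of (ii), the data lie above a packed configuration of height $c$. Its location converges, along a subsequence, to some $u'$ close to $u$. We include countably many such systems in the joint limit. Each of them lies below every plateau of height $c$ which contains $u'$ in its interior. So its limit is at most $c+\cL(u',0;\cdot,T)$. Equality holds because the laws agree, and we conclude as before.
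\end{proof}

\subsection{The threshold for the asymmetry}\label{secSharp}

\begin{prop}\label{sharp}
If $\gamma^4t$ does not tend to infinity, then the conclusion of Theorem~\ref{main} fails for some initial conditions satisfying its other hypotheses.
\end{prop}

\begin{proof}
Along a subsequence $\beta\to\beta_0<\infty$. Take $\zeta_j=\min(j,2\delta\e^{-2})$ for $j\ge1$ and no other particles. Then $f=0$ on $[0,\delta]$ and $f=-\infty$ elsewhere. Proposition~\ref{alg}(b) with one dual particle gives
\[
\E e^{\beta h_\e(0)}=\tau^{-\theta}\,\E\tau^{N_\zeta(2\theta+B(t))},\qquad t=\theta/\gamma .
\]
We have $N_\zeta(v)=0$ for $v\le0$, $N_\zeta(v)\ge v-1$ for $v>0$, and $N_\zeta(v)=\infty$ for $v>2\delta\e^{-2}$. Since $\gamma=\tanh(\beta\e/2)$, also $0\le\beta\e-2\gamma\le(\beta\e)^3/12$. The standard Gaussian bounds give
\[
\E e^{\beta h_\e(0)}\le e^{\beta^3/12}\Big(\tfrac12\min\big(1,(\gamma\theta)^{-1/2}\big)+\delta\sqrt\beta\,e^{\beta\e}\Big).
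\]
If the conclusion held, Fatou's lemma would bound the lower limit of the left side from below by $\E e^{\beta_0\cA(0)}$, for every $\delta$. For $\beta_0=0$ this gives $1\le\frac12$. For $\beta_0>0$ we have $\gamma\theta\to\infty$, and we get a contradiction for small $\delta$.
\end{proof}

\end{document}
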